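\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\title{Displaceability below Ma\~n\'e's critical value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\it Abstract: }Cieliebak, Frauenfelder and Paternain proposed that, over a
closed manifold of zero Euler characteristic, an energy level of a magnetic
system is displaceable exactly when its energy is below the Ma\~n\'e critical
value $c$. Non-displaceability above $c$ is known. We prove the full statement
in all dimensions $n\geq4$, for every metric, potential and magnetic field.
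We disprove it on the two-torus, where the displacement threshold can be an
arbitrarily small fraction of $c$, and we decide it there for generic
potentials. We also construct a stable homotopy from a displaceable
hypersurface to one without contractible closed characteristics. Hence
tameness cannot be dropped from their theorem on Rabinowitz Floer homology.
\tableofcontents

\section{Introduction}

This paper is about the energies at which the level sets of a magnetic system
can be displaced. Let $M$ be a closed connected Riemannian manifold of
dimension $n\geq2$, let $U$ be a smooth function and let $\sigma$ be a closed
2-form on $M$. On $\tau\colon T^*M\to M$ put
$$
 H(q,p)=\tfrac12|p|^2+U(q),\qquad \om=dp\wedge dq+\tau^*\sigma,
$$
and write $\Sigma_k=\{H=k\}$ and $D_k=\{H\leq k\}$. The {\em Ma\~n\'e critical
value} is
$$
 c=\inf_\theta\sup_{q\in\widetilde M}\widetilde H(q,\theta_q).
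$$
Here tildes denote lifts to the universal cover and $\theta$ runs over the
primitives of $\widetilde\sigma$. We allow $\sigma$ to be nonzero on
$\pi_2(M)$, in which case $c=\infty$. Thus $c<\infty$ if and only if
$\widetilde\sigma$ has a bounded primitive.

A compact set $K$ is {\em displaceable} if $\Phi(K)\cap K=\emptyset$ for some
compactly supported Hamiltonian diffeomorphism $\Phi$. We define the {\em
displacement threshold}
$$
 c_d=\sup\{k: D_k\text{ is displaceable}\}.
$$
The level $\Sigma_k$ is displaceable precisely for $k<c_d$, and $c_d=\max U$
if $\chi(M)\neq0$ (Lemma~\ref{lem:threshold}). One of the paradigms of
Cieliebak, Frauenfelder and Paternain~\cite{CFP} therefore reads
\begin{equation}\label{eq:paradigm}
 \chi(M)=0\quad\Longrightarrow\quad c_d=c.
\end{equation}

{\em Above the critical value. }In~\cite{CFP} the Rabinowitz Floer homology
$RFH$ is constructed for tame stable and for virtually contact hypersurfaces,
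and it is used to prove $c_d\leq c$ when $M$ carries a metric of negative
curvature. Merry~\cite{Me}, extending work of Abbondandolo and
Schwarz~\cite{AS}, removed the curvature hypothesis. Bae and
Frauenfelder~\cite{BF} gave another proof.

{\em Below the critical value. }Levels with $k<\max U$ miss a fibre and are
displaceable \cite{Co,AB}. If $U=0$, $\sigma\neq0$ and $\chi(M)=0$, the results
of Laudenbach--Sikorav~\cite{LS} and Polterovich~\cite{Po} give $c_d>0$. The
equality $c_d=c$ has been verified in examples with symmetry: tori and certain
solvmanifolds with non-exact $\sigma$ \cite{GK,BP}, and left-invariant systems
on quotients of the Heisenberg group and of $PSL(2,\R)$ \cite{CFP}.

Our first result establishes \eqref{eq:paradigm} from dimension four on.

\begin{theorem}\label{thm:main}
Suppose that $\dim M\geq4$ and $\chi(M)=0$. Then $\Sigma_k$ is displaceable if
and only if $k<c$. In particular, $RFH(\Sigma_k)=0$ for every $k<c$ for which
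it is defined in~\cite{CFP}.
\end{theorem}

So $c_d$ is determined for every system in dimension at least four. In
dimension two the paradigm is false. Recall that a hypersurface $\Sigma$ is of
{\em contact type} if $\om|_\Sigma$ has a primitive which is a contact form.

\begin{theorem}\label{thm:torus}
Let $M=\T^2$.

(a) If $k>\max U$ and $\Sigma_k$ is of contact type, then $\Sigma_k$ is not
displaceable.

(b) For the flat metric, $U=0$ and any $C>0$ there is an exact $\sigma$ such
that $c>C$, while all levels $\Sigma_k$ with $k\geq1/2$ are of contact type.
In particular $c_d<1/2$.
\end{theorem}

The contact form in (a) need not extend to a primitive of $\om$ on $D_k$.
Contreras, Macarini and Paternain~\cite{CMP} found that with such forms the
critical level over $\T^2$ can be of contact type. Our example is a
quantitative version of theirs, and the new point is the obstruction (a).

Generically this is the only obstruction to \eqref{eq:paradigm} on $\T^2$.
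For $\sigma=d\theta$ let $L(q,v)=\frac12|v|^2-U(q)+\theta_q(v)$ be the
Lagrangian of the system.

\begin{theorem}\label{thm:generic}
Let $M=\T^2$, $\sigma=d\theta$ and $c>\max U$. Suppose that $L$ has only one
minimizing measure with zero rotation vector. Then $c_d=c$ if and only if
$\Sigma_c$ is not of contact type.
\end{theorem}

By Ma\~n\'e~\cite{Ma}, the uniqueness hypothesis holds for a residual set of
potentials.

In dimension three our result is partial. For $k\geq\max U$ define the {\em
action} of a smooth map $u\colon D^2\to M$ with boundary curve $\gamma$ by
\begin{equation}\label{eq:Ak}
 A_k(u)=\int\sqrt{2(k-U(\gamma))}\,|\dot\gamma|\,dt+\int_{D^2}u^*\sigma .
\end{equation}

\begin{theorem}\label{thm:three}
(a) If $\dim M=3$, $k\geq\max U$ and $A_k(u)<0$ for some embedded disk $u$,
then $\Sigma_k$ is displaceable.

(b) Let $M$ be orientable, of any dimension $n\geq2$, with $\chi(M)=0$. Then
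all compact subsets of $(T^*M,\om)$ are displaceable if and only if $c=\infty$.
\end{theorem}

{\em Stability and tameness. }A 1-form $\lambda$ {\em stabilizes} a
hypersurface $\Sigma$ if the line field $\ker(\om|_\Sigma)$ is transverse to
$\ker\lambda$ and contained in $\ker d\lambda$. A {\em stable homotopy} is a
smooth family of closed connected separating hypersurfaces with stabilizing
forms. By \cite[Theorem 1.1]{CFP}, $RFH$ vanishes for displaceable
hypersurfaces, is nonzero in the absence of contractible closed
characteristics, and is invariant under {\em tame} stable homotopies.
Tameness means that the periods of contractible closed characteristics are
bounded by a fixed multiple of the absolute value of the area they enclose.
Kang~\cite{Ka} notes that no counterexample to invariance in greater
generality was known.

\begin{theorem}\label{thm:tame}
In $(T^*\T^3,dp\wedge dq)$ there is a stable homotopy $(S_t,\lambda_t)$,
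$t\in[0,1]$, such that no closed characteristic of $S_0$ is contractible in
$T^*\T^3$, and $S_1$ is displaceable.
\end{theorem}

Thus no extension of $RFH$ to all stable hypersurfaces can have the three
properties above with the word ``tame'' omitted. We do not claim that $S_1$
itself is tame.

{\em Methods. }A disk of negative action exists whenever $\max U\leq k<c$, and
for $n\geq4$ it can be embedded. Using Wilson's plugs~\cite{Wi} we build a
vector field whose recurrent orbits are standard circles in disjoint balls.
We move these circles once to the boundary of that disk and once to very short
loops. This yields two Hamiltonian images of $D_k$ which a translation by an
exact 1-form separates. Controlling the recurrence of a vector field and then
averaging, in the spirit of Sullivan~\cite{Su}, is also the strategy
of~\cite{LS,Po}. On $\T^2$ we argue by surgery. We replace $D_k$ and a
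displaced copy of it by star-shaped domains, and apply Wendl's
classification~\cite{We} of the exact fillings of $\T^3$.

The following cases of \eqref{eq:paradigm} are not settled here.

\begin{question}
Is $c_d=c$ for all systems on closed 3-manifolds? Is it so on the Klein bottle?
\end{question}

\section{Displaceability and action}

Our sign convention is $i_{X_h}\om=-dh$. A Hamiltonian can be cut off outside
the trace of a compact set under its flow. So in order to displace a compact
set we may use Hamiltonian isotopies without compact support. One example is
the fibrewise translation $T_{df}(q,p)=(q,p+d_qf)$, generated by $-f\circ\tau$.

\begin{lemma}\label{lem:threshold}
Each of $\Sigma_k$ and $D_k$ is displaceable if and only if $k<c_d$. Moreover
$\max U\leq c_d\leq c$, and $c_d=\max U$ if $\chi(M)\neq0$.
\end{lemma}

\begin{proof}
A map displacing $D_k$ or $\Sigma_k$ also displaces $D_{k'}$, respectively
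$\Sigma_{k'}$, for $k'$ near $k$. Hence $D_k$ is displaceable exactly for
$k<c_d$. If $k<\max U$, choose $f$ with all its critical points in $\{U>k\}$.
Translation by a large multiple of $df$ displaces $D_k$, so $c_d\geq\max U$.

Next let $\Phi$ displace $\Sigma_k$, where $k\geq\max U$. We claim that
$k<c_d$. After increasing $k$ slightly, $D_k$ is a disk bundle, so $D_k$,
$\Sigma_k$ and $E=\{H\geq k\}$ are connected. Suppose that $\Phi(\Sigma_k)$
lies in the interior of $D_k$. Then $E$ is connected, unbounded and disjoint
from $\Phi(\Sigma_k)$, hence disjoint from $\Phi(D_k)$. This is impossible
because $\Phi$ preserves volume. Thus $\Phi(\Sigma_k)$ misses $D_k$, and by
symmetry $\Sigma_k$ misses $\Phi(D_k)$. As $D_k$ is connected,
$\Phi(D_k)\cap D_k=\emptyset$, which proves the claim.

For the remaining assertions we may pass to the orientation cover. This does
not change $c$, and displacing isotopies lift. For orientable $M$ and $k>c$,
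the level $\Sigma_k$ is non-displaceable by \cite[Theorem 1.1]{Me}. Finally,
for $k\geq\max U$ the set $D_k$ contains the zero section, which has
self-intersection number $\pm\chi(M)$.
\end{proof}

{\bf Action. }Call a compact set $K\subset T^*M$ {\em admissible} if it meets
every fibre and its support function
$$
 F_K(q,v)=\max\{p(v):(q,p)\in K\}
$$
is continuous on $TM$. For a smooth disk $u$ with boundary $\gamma$ set
$$
 A_K(u)=\int F_K(\dot\gamma)\,dt+\int_{D^2}u^*\sigma.
$$
For $k\geq\max U$ the set $D_k$ is admissible and $A_{D_k}=A_k$. If
$\sigma=d\theta$, we also set $A_K(\gamma)=\int(F_K+\theta)(\dot\gamma)\,dt$ for
every closed curve $\gamma$. These numbers are unchanged by orientation
preserving reparametrizations.

\begin{lemma}\label{lem:lift}
Every diffeomorphism $\psi$ of $M$ isotopic to the identity is covered by a
fibrewise affine Hamiltonian diffeomorphism $\Psi$ of $(T^*M,\om)$ such that
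$$
 A_{\Psi(K)}(\psi\circ u)=A_K(u)
$$
for all admissible $K$ and all disks $u$. If $\sigma=d\theta$, the same
identity holds for closed curves.
\end{lemma}

\begin{proof}
Let $\psi_t$ be an isotopy from the identity to $\psi$, generated by $Y_t$. Put
$$
 \beta_t=-\int_0^t\psi_s^*(i_{Y_s}\sigma)\,ds,\qquad
 \Psi_t(q,p)=\big(\psi_t(q),(p+\beta_t)\circ(d_q\psi_t)^{-1}\big).
$$
The generator of $\Psi_t$ is the cotangent lift of $Y_t$ minus the vertical
field defined by $i_{Y_t}\sigma$. Its contraction with $\om$ is
$$
 -d(p(Y_t))+\tau^*i_{Y_t}\sigma-\tau^*i_{Y_t}\sigma=-d(p(Y_t)),
$$
so $\Psi=\Psi_1$ is Hamiltonian. We have
$F_{\Psi(K)}(d\psi(v))=F_K(v)+\beta_1(v)$. In particular $\Psi$ and $\Psi^{-1}$
preserve admissibility. By Cartan's formula $d\beta_1+\psi^*\sigma=\sigma$, and
if $\sigma=d\theta$ then $\beta_1+\psi^*\theta-\theta$ is exact. Both
identities now follow from Stokes' theorem.
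\end{proof}

{\bf A criterion. }All our displacements come from the next lemma.

\begin{lemma}\label{lem:criterion}
Let $K$ be admissible, let $\Psi_+,\Psi_-$ be maps as in Lemma~\ref{lem:lift},
and put $K_\pm=\Psi_\pm^{-1}(K)$. Let $Z$ be a vector field on $M$ such that
$$
 G=F_{K_+}(Z)+F_{K_-}(-Z)
$$
has negative integral for every $Z$-invariant Borel probability measure. Then
$K$ is displaceable.
\end{lemma}

\begin{proof}
The invariant probability measures form a compact set, so there is a smooth
$G_1\geq G$ whose integrals are still negative. Let $\phi_t$ be the flow of
$Z$. For large $T$ the function $\frac1T\int_0^TG_1\circ\phi_t\,dt$ is negative
everywhere. Otherwise a limit of measures equidistributed on long orbit
segments would be invariant and give $G_1$ a non-negative integral. Set
$f=\int_0^T(1-t/T)\,G_1\circ\phi_t\,dt$. Integration by parts gives
$$
 G_1+df(Z)=\frac1T\int_0^TG_1\circ\phi_t\,dt<0 .
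$$
If $p_\pm\in K_\pm$ lie in the same fibre, then
$(p_++df-p_-)(Z)\leq G+df(Z)<0$. Hence $T_{df}(K_+)\cap K_-=\emptyset$, and
$\Psi_-\circ T_{df}\circ\Psi_+^{-1}$ displaces $K$.
\end{proof}

\section{Dimension at least three}

\subsection{A vector field with standard recurrence}

Let $\p_\vartheta$ be the generator of the rotations of the first factor of
$\R^2\times\R^{n-2}$. The following is a variant of Wilson's
construction~\cite{Wi}.

\begin{lemma}\label{lem:plug}
Suppose $n\geq3$ and $\chi(M)=0$. There are a vector field $Z$ on $M$,
embeddings $e_1,\dots,e_m\colon\R^2\times\R^{n-2}\to M$ with disjoint images,
and compact rotation invariant sets
$Q_i\subset(\R^2\setminus\{0\})\times\R^{n-2}$, such that
$e_i^*Z=\p_\vartheta$ along $Q_i$ and all forward limit sets of $Z$ lie in
$\bigcup_ie_i(Q_i)$.
\end{lemma}

\begin{proof}
Choose a nowhere vanishing vector field $Z_0$. In
$\R^{n-1}=\R^2\times\R^{n-3}$, with coordinates $(x,y)$, let $B$ be the closed
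ball of radius 3 and let $N=\{1\leq|x|\leq2,\ |y|\leq1\}$.

{\bf Step 1: }{\em There are finitely many disjoint embedded copies of $B$,
transverse to $Z_0$, such that every forward orbit of $Z_0$ meets one of the
corresponding copies of $N$.}

Take finitely many flow boxes $\R^{n-1}\times(-2,2)$, in which $Z_0$ points
vertically upwards, such that the subsets $B\times[-1,1]$ cover $M$. We treat
them one at a time. For $\xi\in B$ the segment $\{\xi\}\times[1,3/2]$ meets the
disks chosen so far in a finite set. So there is a small horizontal copy of
$B$, at a height in $(1,3/2)$, which misses those disks and whose copy of $N$
has an interior point on the segment. Finitely many such disks serve for all
$\xi\in B$, and a small change of heights makes them disjoint. Every forward
orbit starting in $B\times[-1,1]$ meets one of the new copies of $N$.

{\bf Step 2: }{\em Inserting the plugs.}

Flow these disks forward for a short time and multiply $Z_0$ by a constant.
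We obtain disjoint boxes $B\times[-2,2]$ in which $Z_0=\p_z$, with the disks as
bottoms. In each box replace $Z_0$ by
$$
 Z=a\,\p_z+b\,\p_\vartheta .
$$
Here $a,b$ are smooth functions, invariant under rotations of $x$, with
$(a,b)=(1,0)$ near the boundary of the box. We take $a\geq0$ even in $z$ and
vanishing exactly on $N\times\{\pm1\}$, and $b$ odd in $z$ with $b=1$ on
$N\times\{1\}$.

In a box, $|x|$ and $y$ are constant along orbits. An orbit entering at a
point of $(B\setminus N)\times\{-2\}$ reaches the top after rotating by
$\int_{-2}^2(b/a)\,dz=0$, so it leaves where the $Z_0$-orbit does. An orbit
entering in $N\times\{-2\}$ converges to a circle in $N\times\{-1\}$. An orbit
starting in a box either reaches the top or converges to a circle in
$N\times\{\pm1\}$. By Step 1, every forward orbit of $Z$ therefore converges to
a circle in one of the sets $N\times\{\pm1\}$.

The halves $\{z>0\}$ and $\{z<0\}$ of the interior of a box are equivariantly
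diffeomorphic to $\R^2\times\R^{n-2}$. These diffeomorphisms give the $e_i$,
after composing with a reflection of $\R^2$ for the lower halves.
\end{proof}

\subsection{Displacement}

\begin{proposition}\label{prop:displace}
Suppose $n\geq3$ and $\chi(M)=0$. If $K$ is admissible and $A_K(u)<0$ for some
embedded disk $u$, then $K$ is displaceable.
\end{proposition}

\begin{proof}
Extend $u$ to an embedding $j\colon\R^2\times\R^{n-2}\to M$ with
$j|_{D^2\times\{0\}}=u$. Write $\Delta(\rho,w)=\{|x|\leq\rho\}\times\{w\}$, and
let a bar denote reversal of orientation. The action of $j\Delta(\rho,w)$ is
continuous in $(\rho,w)$, and that of $j\bar\Delta(\rho,w)$ tends to $0$ as
$(\rho,w)\to(0,0)$. So there is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:negative}
 A_K\big(j\Delta(\rho_+,w)\big)+A_K\big(j\bar\Delta(\rho_-,w)\big)<0
\end{equation}
whenever $|\rho_+-1|<\eta$, $0<\rho_-<\eta$ and $|w|<\eta$.

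Take $Z,e_i,Q_i$ from Lemma~\ref{lem:plug}. The radii of the circles in the
$Q_i$ lie in a compact interval $I\subset(0,\infty)$. Choose radial
diffeomorphisms $h_\pm$ of $\R^2$ such that $h_+$ sends the radii in $I$ into
$(1-\eta,1+\eta)$ and $h_-$ sends them into $(0,\eta)$. Choose embeddings
$v_i\colon\R^{n-2}\to\{|w|<\eta\}$ with disjoint images and put
$$
 e_i^\pm=j\circ(h_\pm\times v_i).
$$
If $M$ is orientable we compose $v_i$ with a reflection, where necessary, so
that $e_i^\pm$ and $e_i$ induce the same orientation. For each sign the
embeddings $e_i^\pm$ have disjoint images. By the disk theorem
\cite[Chapter 8, \S3]{Hi} there are diffeomorphisms $\psi_\pm$ of $M$, isotopic
to the identity, such that for all $i$
$$
 \psi_\pm\circ e_i=e_i^\pm\quad\text{on a closed round ball containing }Q_i .
$$

Let $\Psi_\pm$ be their lifts, and let $K_\pm$ and $G$ be as in
Lemma~\ref{lem:criterion}. An orbit $\gamma$ of $Z$ in $e_i(Q_i)$ has period
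$2\pi$ and bounds $e_i\Delta$ for some $\Delta=\Delta(\rho,w)$ with $\rho\in I$.
The integrals of $\sigma$ over $e_i\Delta$ and $e_i\bar\Delta$ cancel. Hence
Lemma~\ref{lem:lift} and \eqref{eq:negative} give
$$
 \int_0^{2\pi}G(\gamma(t))\,dt
 =A_{K_+}(e_i\Delta)+A_{K_-}(e_i\bar\Delta)
 =A_K(e_i^+\Delta)+A_K(e_i^-\bar\Delta)<0 .
$$
By Poincar\'e recurrence every invariant probability measure is carried by
these orbits, so it gives $G$ a negative integral. Now apply
Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Embedded disks of negative action}

\begin{lemma}\label{lem:disk}
If $\max U\leq k<c$, there is a smooth disk $u$ with $A_k(u)<0$. If $n\geq4$,
it can be chosen embedded.
\end{lemma}

\begin{proof}
If $\sigma$ is nonzero on $\pi_2(M)$, take a sphere on which $\sigma$ has
negative integral and view it as a disk with constant boundary. Otherwise let
$\theta$ be a primitive of $\widetilde\sigma$. The Lagrangian description of
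$c$ (\cite[Appendix A]{BuP}, \cite[Section 5.1]{CFP}) says that for $k<c$ there
is an absolutely continuous closed curve $\gamma$ in $\widetilde M$ with
$$
 \int\big(\tfrac12|\dot\gamma|^2+k-\widetilde U(\gamma)
 +\theta(\dot\gamma)\big)\,dt<0 .
$$
Since $\sqrt{2(k-U)}\,|v|\leq\frac12|v|^2+k-U$, it suffices to approximate
$\gamma$ in $W^{1,1}$ by a smooth loop, fill this loop by a disk and project to
$M$.

Let $n\geq4$. The action is continuous in the $C^1$-topology, so we may assume
that $u$ embeds the disk of some radius $r_0>0$. After a further generic
perturbation all loops $u_r(t)=u(re^{it})$, $r_0\leq r\leq1$, are embedded.
Indeed, $\dot u_r(t)=0$ and $u_r(t)=u_r(t')$ are conditions of codimension $n$
on two and three parameters respectively. Extend $u_r$ to an ambient isotopy
$\psi_r$ with $\psi_{r_0}=\mathrm{id}$. The embedded disk
$z\mapsto\psi_1(u(r_0z))$ has the same boundary as $u$. It also has the same
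integral of $\sigma$, by Stokes' theorem for the map
$(z,r)\mapsto\psi_r(u(r_0z))$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $M$ be an orientable 3-manifold and suppose $c=\infty$. Then for every
$k\geq\max U$ there is an embedded disk $u$ with $A_k(u)<0$.
\end{lemma}

\begin{proof}
We first show that $\int_S\sigma\neq0$ for some embedded sphere or torus $S$.
The $\ell^1$-seminorm on $H_2(M;\R)$ is twice the Thurston seminorm
\cite[Corollary 6.18]{Ga}, whose null space is spanned by embedded spheres and
tori \cite[Theorem 1]{Th}. Suppose that $[\sigma]$ vanishes on this space, and
so in particular on $\pi_2(M)$. Then $\sigma$ is an $\ell^1$-bounded functional
on smooth singular 2-cycles. By the Hahn--Banach theorem, $\sigma=b+\delta a$
as cochains, with $b$ bounded.

Fix a smooth triangulation of $M$. The lift of a contractible edge loop with
$N$ edges bounds, by coning, a chain of $N$ singular triangles in
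$\widetilde M$. The integral of $\widetilde\sigma$ over this chain is $O(N)$. A
loop of length $\ell$ can be pushed to an edge loop with $O(\ell)$ edges by a
homotopy of area $O(\ell)$. Therefore
$|\int u^*\sigma|\leq C\,\mathrm{length}(\p u)$ for all disks $u$. So
$A_k\geq0$ for large $k$, contrary to Lemma~\ref{lem:disk}.

Thus $S$ exists. We define an immersion $u_N$ of a disk into $S$, and a
function $h$ on the disk which is injective on each fibre of $u_N$. If
$S=\R^2/\Z^2$, project the round disk of radius $N$ and take
$h=x_1+\sqrt2\,x_2$. The boundary has length $O(N)$, and
$\int u_N^*\sigma=\pi N^2\int_S\sigma+O(N)$. If $S=S^2$, use colatitude and
longitude on the rectangle $[1/N,\pi-1/N]\times[0,2\pi N]$ with slightly
rounded corners, and let $h$ be the second coordinate. The boundary has length
$O(1)$, and $\int u_N^*\sigma=N\int_S\sigma+O(1)$.

In both cases $A_k(u_N)<0$ for large $N$ and a suitable orientation. For small
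$\eps>0$ the map $(u_N,\eps h)$ into a tubular neighbourhood $S\times(-1,1)$ is
an embedding of negative action.
\end{proof}

\section{The two-torus}

In this section $M=\T^2=\R^2/\Z^2$. We write $\varphi$ for the polar angle of
$(p_1,p_2)$, so that $d\varphi$ is a closed 1-form off the zero section. A {\em
constant form} is a linear combination of $dq_1$ and $dq_2$ with constant
coefficients. We omit $\tau^*$ from the notation.

\subsection{Levels of contact type}

Let $\xi_0=\ker(\cos\varphi\,dq_1+\sin\varphi\,dq_2)$ on $\T^3$. A {\em
star-shaped domain} in $T^*\T^2$ is a set $\{(p_1^2+p_2^2)^{1/2}\leq
g(q,\varphi)\}$ with $g$ smooth and positive. We use three known results.

\begin{itemize}
\item[(F1)] Every strongly symplectically fillable contact structure on $\T^3$
is contactomorphic to $\xi_0$ (Eliashberg~\cite{El}, using the Giroux--Kanda
classification of tight contact structures).
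\item[(F2)] Every exact filling of $(\T^3,\xi_0)$ is symplectomorphic to a
star-shaped domain in $(T^*\T^2,dp\wedge dq)$ (Wendl \cite[Theorem 4]{We}).
\item[(F3)] Any two exact Lagrangian tori in $(T^*\T^2,p\,dq)$ intersect.
Indeed, the first is Hamiltonian isotopic to the zero section (Dimitroglou
Rizell, Goodman and Ivrii \cite[Theorem B]{DGI}), and the zero section meets
every closed exact Lagrangian (Gromov~\cite{Gr}).
\end{itemize}

\begin{proposition}\label{prop:contact}
If $k>\max U$ and $\Sigma_k$ is of contact type, then $D_k$ is not
displaceable.
\end{proposition}

\begin{proof}
Write $K=D_k$ and $\Sigma=\Sigma_k$, and let $\alpha$ be a contact form with
$d\alpha=\om|_\Sigma$. The functions $q_1,q_2,\varphi$ identify $\Sigma$ with
$\T^3$. Since $\Sigma\to\T^2$ has a section, $\sigma=d\theta$ is exact. Put
$\lambda=p\,dq+\theta$ and $\zeta=d\varphi$. We write $\sim$ for equality up to
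an exact form. There are $\kappa\in\R$ and a constant form $b$ with
\begin{equation}\label{eq:class}
 \alpha\sim\lambda+\kappa\zeta+b\quad\text{on }\Sigma .
\end{equation}

{\bf Step 1: }{\em An exact filling of $(\Sigma,\alpha)$.}

Orient $\Sigma$ as the boundary of $(K,\om^2)$. As $\alpha-\lambda$ is closed,
$$
 \int_\Sigma\alpha\wedge d\alpha=\int_\Sigma\lambda\wedge d\lambda
 =\int_K\om^2>0 .
$$
Thus $\alpha\wedge d\alpha>0$, and the Liouville field of any local primitive
of $\om$ extending $\alpha$ points out of $K$. By (F1), $\ker\alpha$ is
contactomorphic to $\xi_0$. The map $\varphi\mapsto\varphi+\pi$ reverses the
coorientation of $\xi_0$, so coorientations can be matched. Hence there are a
star-shaped domain $P$ and a diffeomorphism $\iota\colon\p P\to\Sigma$ with
$\iota^*\alpha=p\,dq|_{\p P}$.

Assume now that a compactly supported Hamiltonian diffeomorphism $\Phi$
displaces $K$. Let $K'=\Phi(K)$, let $W$ be the complement of the interiors of
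$K$ and $K'$, and let $\zeta'=\Phi_*\zeta$. The closed form $\zeta$ is defined
on $W\cup K'$, the closed form $\zeta'$ is defined on $W\cup K$, and they agree
outside a compact set. Since $K$ retracts to $\T^2$, there are constant forms
$w,w'$ with
$$
 \zeta'\sim w\quad\text{and}\quad\Phi^*\zeta\sim w'\qquad\text{on }K .
$$

{\bf Step 2: }{\em $w=w'$.}

Let $e$ be a constant form. Then $\Phi^*e\sim e$, because $\Phi$ is isotopic to
the identity. The closed 3-form $\zeta\wedge\zeta'\wedge e$ on $W$ has compact
support, so Stokes' theorem gives
$$
 0=\int_\Sigma\zeta\wedge\zeta'\wedge e
   +\int_\Sigma\Phi^*(\zeta\wedge\zeta'\wedge e)
  =\int_\Sigma\zeta\wedge w\wedge e+\int_\Sigma w'\wedge\zeta\wedge e .
$$
The right-hand side equals $\pm2\pi\int_{\T^2}(w-w')\wedge e$. As $e$ is
arbitrary, $w=w'$.

{\bf Step 3: }{\em Surgery.}

On $W$ consider the primitive
$$
 \mu=\lambda+\kappa(\zeta+\zeta'-w)+b
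$$
of $\om$. By \eqref{eq:class}, $\mu\sim\alpha$ on $\Sigma$. Since $\Phi$ is
Hamiltonian, $\Phi^*\lambda\sim\lambda$. With Step 2 this gives
$$
 \Phi^*\mu\sim\lambda+\kappa(w'+\zeta-w)+b\sim\alpha\quad\text{on }\Sigma.
$$
After adding to $\mu$ the differential of a compactly supported function, we
have $\mu|_\Sigma=\alpha=(\Phi^*\mu)|_\Sigma$. By Step 1 the Liouville field of
$\mu$ points into $W$ along both boundary components. Using the Liouville
collars, glue two copies of $(P,p\,dq)$ to $(W,\mu)$ along $\iota$ and
$\Phi\circ\iota$. We obtain a connected exact symplectic manifold $(X,d\mu)$.
It contains two disjoint tori $L,L'$ on which $\mu$ vanishes, namely the zero
sections of the two copies of $P$.

{\bf Step 4: }{\em The contradiction.}

For large $R$, on the hypersurface $\{p_1^2+p_2^2=R^2\}\subset W$ we have
$$
 R^{-1}\mu=\cos\varphi\,dq_1+\sin\varphi\,dq_2
 +R^{-1}(\theta+2\kappa\,d\varphi-\kappa w+b).
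$$
This is a positive contact form, and by Gray's theorem its kernel is isotopic
to $\xi_0$. So the hypersurface bounds in $X$ an exact filling of
$(\T^3,\xi_0)$ containing $L$ and $L'$. Identify this filling with a
star-shaped domain by (F2). There $\mu-p\,dq$ is closed, so
$\mu\sim p\,dq+e$ for a constant form $e$. Fibrewise translation by $e$ maps
$L$ and $L'$ to disjoint exact Lagrangian tori. This contradicts (F3).
\end{proof}

\subsection{An example}\label{ss:example}

Take the flat metric and $U=0$, and let $(\rho,\vartheta)$ be polar coordinates
around a point of $\T^2$. Choose smooth functions
$h,\beta\colon[0,\infty)\to[0,1]$ as follows. The function $h$ is
non-decreasing, vanishes near $0$ and equals $1$ on $[1,\infty)$. The function
$\beta$ equals $1$ on $[0,1/8]$ and vanishes on $[1/4,\infty)$. For
$0<\eps<1/8$ and $0<\delta\leq1$ put
$$
 \theta=g(\rho)\,d\vartheta,\qquad
 g(\rho)=\delta\,\frac{h(\rho/\eps)\,\beta(\rho)}{\log(1/\rho)},
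$$
and extend $\theta$ by zero to $\T^2$. Write $d\theta=f\,dq_1\wedge dq_2$, so
that $|\theta|=g/\rho$ and $f=g'/\rho$.

For $\rho\leq1/8$ we have
$\rho g'\geq\delta h(\rho/\eps)/\log^2(1/\rho)\geq g^2$. Outside this disk
$\theta$ does not depend on $\eps$. So we can fix $\delta$, independently of
$\eps$, such that
\begin{equation}\label{eq:pointwise}
 \text{at every point of $\T^2$,}\qquad
 f\geq|\theta|^2\quad\text{or}\quad|\theta|+|f|<1 .
\end{equation}

\begin{lemma}\label{lem:example}
For $\sigma=t\,d\theta$ with $t\in[0,1]$ and for every $k\geq1/2$, the
primitive $\alpha=p\,dq+t\theta-d\varphi$ of $\om$ restricts to a contact form
on $\Sigma_k$. For $t=1$,
$$
 c\geq\frac12\Big(\frac{\delta}{\eps\log(1/\eps)}\Big)^2 .
$$
\end{lemma}

\begin{proof}
Condition \eqref{eq:pointwise} persists when $\theta$ is multiplied by
$t\in[0,1]$, and the first assertion uses nothing else. So let $t=1$.
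Hamilton's equations are $\dot q=p$, $\dot p_1=fp_2$, $\dot p_2=-fp_1$. Hence
$\dot\varphi=-f$ and
$$
 \alpha(X_H)=|p|^2+\theta(\dot q)+f .
$$
On $\Sigma_k$ we have $|p|\geq1$. In the first case of \eqref{eq:pointwise},
$\alpha(X_H)\geq|p|^2-|p||\theta|+|\theta|^2>0$. In the second case,
$\alpha(X_H)\geq|p|^2(1-|\theta|-|f|)>0$. Since $X_H$ spans the kernel of
$d\alpha|_{\Sigma_k}$, the form $\alpha$ is contact.

Every primitive of $\widetilde\sigma$ on $\R^2$ has integral
$2\pi\delta/\log(1/\eps)$ over a lift of the circle $\{\rho=\eps\}$. Its norm
is therefore at least $\delta/(\eps\log(1/\eps))$ somewhere on that circle.
\end{proof}

\subsection{Non-contractible curves}

\begin{lemma}\label{lem:pair}
Let $\sigma=d\theta$ be any exact form on $\T^2$ and let $K$ be admissible.
Suppose that $\gamma_+,\gamma_-$ are smoothly embedded closed curves in
opposite nonzero homology classes with $A_K(\gamma_+)+A_K(\gamma_-)<0$. Then
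$K$ is displaceable.
\end{lemma}

\begin{proof}
Choose linear coordinates $(x,y)\in\R^2/\Z^2$ in which $\gamma_+$ is homologous
to $\gamma(t)=(t,0)$. The only invariant probability measure of
$Z=\p_x+\sin^2(\pi y)\,\p_y$ is carried by $\gamma$. There are diffeomorphisms
$\psi_\pm$, isotopic to the identity, such that $\psi_+$ maps $\gamma$ to
$\gamma_+$ and $\psi_-$ maps the reversed curve $\bar\gamma$ to $\gamma_-$. By
Lemma~\ref{lem:lift},
$$
 \int_0^1G(\gamma(t))\,dt=A_{K_+}(\gamma)+A_{K_-}(\bar\gamma)
 =A_K(\gamma_+)+A_K(\gamma_-)<0 ,
$$
so Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{A stable homotopy}\label{sec:stable}

We suspend the levels of Section~\ref{ss:example}, in the same way as Macarini
and Paternain \cite[Proposition 2.3]{MP} suspend a single stable level. With
$\theta$ as in that section and $t\in[0,1]$, let
$$
 K_t=\{(q,p):|p-t\theta_q|\leq1\}\subset(T^*\T^2,dp\wedge dq).
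$$
By Lemma~\ref{lem:example} and translation by $t\theta$, there is a smooth
family of primitives of $dp\wedge dq$ near $\p K_t$ which restrict to contact
forms $\alpha_t$ on $\p K_t$. Their Liouville fields point outwards, by Step 1
in the proof of Proposition~\ref{prop:contact}. For small $\eta>0$ the
Liouville flows give collars $[1-3\eta,1]\times\p K_t\subset K_t$, depending
smoothly on $t$, on which $dp\wedge dq=d(r\alpha_t)$.

Use coordinates $(z,y)$ on $T^*S^1$, with symplectic form $dy\wedge dz$. Choose
a regular embedded curve $(r(s),y(s))$, $s\in[-1,1]$, in
$[1-3\eta,1]\times[-1,1]$ such that
\begin{itemize}
\item $r$ is even, $y$ is odd, and $r(\pm1)=1-3\eta$;
\item $y'\geq0$, $y'(0)>0$ and $yr'\leq0$;
\item $y=\pm1$ wherever $r\leq1-\eta$.
\end{itemize}
Let $S_t\subset T^*\T^2\times T^*S^1=T^*\T^3$ be the union of the {\em side}
$$
 \{(r(s),x,z,y(s)):s\in[-1,1],\ x\in\p K_t,\ z\in S^1\}
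$$
and the two {\em caps} $(K_t\setminus\text{collar})\times S^1\times\{\pm1\}$.
This is a smooth family of closed connected hypersurfaces, each bounding a
compact domain in $K_t\times S^1\times[-1,1]$.

Choose a smooth function $m(r)\geq0$ which vanishes near $1-3\eta$ and equals
$r-1+2\eta$ for $r\geq1-\eta$. Define a smooth 1-form on $S_t$ by
$$
 \lambda_t=m(r)\,\alpha_t+y\,dz\ \text{ on the side},\qquad
 \lambda_t=\pm dz\ \text{ on the caps}.
$$

\begin{lemma}\label{lem:stable}
$(S_t,\lambda_t)$ is a stable homotopy, and no closed characteristic of $S_0$
is contractible in $T^*\T^3$.
\end{lemma}

\begin{proof}
On the caps the characteristics are the $z$-circles, and both claims are clear
there. On the side the symplectic form restricts to
$$
 r'\,ds\wedge\alpha_t+r\,d\alpha_t+y'\,ds\wedge dz .
$$
Its kernel is spanned by $V=y'R_t-r'\p_z$, where $R_t$ is the Reeb field of
$\alpha_t$. We compute
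$$
 i_Vd\lambda_t=r'y'\,(1-m'(r))\,ds,\qquad \lambda_t(V)=m(r)\,y'-yr' .
$$
Where $y'>0$ we have $r\geq1-\eta$, so $m'=1$ and $m>0$. Where $y'=0$ we have
$r'\neq0$ and $y\neq0$, so $yr'<0$. In both cases $i_Vd\lambda_t=0$ and
$\lambda_t(V)>0$.

The field $R_0$ generates the flat geodesic flow on $\p K_0$. Along an orbit of
$V$ in $S_0$ the parameter $s$ is constant. So the pair $(\tau(x),z)$ moves in
$\T^3$ with constant nonzero velocity, and a closed orbit is nonzero in
homology. This pair is homotopic to the projection of the orbit to $\T^3$,
because the collar retracts to $\p K_0$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem~\ref{thm:main}}
If $\max U\leq k<c$, then $D_k$ is displaceable by Lemma~\ref{lem:disk} and
Proposition~\ref{prop:displace}. With Lemma~\ref{lem:threshold} this gives
$c_d=c$ and the first assertion. The second follows because $RFH$ vanishes for
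displaceable hypersurfaces \cite[Theorem 1.1(c)]{CFP}.\qed

\subsection{Proof of Theorem~\ref{thm:torus}}
Part (a) follows from Proposition~\ref{prop:contact} and
Lemma~\ref{lem:threshold}. Part (b) follows from (a) and
Lemma~\ref{lem:example}, since $\eps\log(1/\eps)\to0$ as $\eps\to0$.\qed

\subsection{Proof of Theorem~\ref{thm:generic}}
If $\Sigma_c$ is of contact type, then a nearby level $\Sigma_k$ with
$\max U<k<c$ is of contact type as well. So $c_d<c$ by
Theorem~\ref{thm:torus}(a).

Suppose that $\Sigma_c$ is not of contact type. The universal and abelian
covers of $\T^2$ coincide. Hence $\int(L+c)\,d\nu\geq0$ for every invariant
probability measure $\nu$ of the Euler--Lagrange flow with zero rotation
vector, with equality exactly for the minimizing one. We use two known results.
\begin{itemize}
\item[(i)] There is a nonempty finite family of disjoint simple closed orbits
of energy $c$ in $\T^2$ which is the oriented boundary of an open set, and over
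which $L+c$ has total integral zero \cite[Theorem 1.1]{ABM}.
\item[(ii)] If the minimizing measure with zero rotation vector is unique and
ergodic, then $\Sigma_c$ is of contact type \cite[Lemma 3.1]{MP}.
\end{itemize}
The non-contractible curves in (i) are disjoint and their homology classes add
up to zero, so they can be grouped into pairs with opposite classes. Each such
pair, and each contractible curve, carries an invariant measure with zero
rotation vector. The corresponding integrals of $L+c$ are non-negative and have
sum zero, so they all vanish. A contractible curve would therefore carry the
minimizing measure, which (ii) excludes.

So there is a pair $\gamma_\pm$ with opposite nonzero classes and total
integral zero. Along an orbit of energy $c$ we have
$L+c=\sqrt{2(c-U)}\,|v|+\theta(v)$. Thus
$A_{D_c}(\gamma_+)+A_{D_c}(\gamma_-)=0$, and the sum becomes negative when
$D_c$ is replaced by $D_k$ with $\max U\leq k<c$. By Lemma~\ref{lem:pair},
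$c_d=c$.\qed

\subsection{Proof of Theorem~\ref{thm:three}}
Closed 3-manifolds have zero Euler characteristic, so (a) is a case of
Proposition~\ref{prop:displace}. In (b), if $c<\infty$ then $D_c$ is not
displaceable by Lemma~\ref{lem:threshold}. Let $c=\infty$. Every compact set
lies in some $D_k$. For $n\geq4$ we apply Theorem~\ref{thm:main}, and for $n=3$
we apply Lemma~\ref{lem:three} and Proposition~\ref{prop:displace}. For $n=2$
we have $M=\T^2$ and $\sigma$ is not exact. After a fibrewise translation
$\sigma$ is a nonzero constant multiple of $dq_1\wedge dq_2$. As
in~\cite{GK}, the Hamiltonian flow of $p_1$ then changes $p_2$ at a constant
nonzero rate and displaces every compact set.\qed

\subsection{Proof of Theorem~\ref{thm:tame}}
Take the homotopy of Section~\ref{sec:stable}, with $\eps$ so small that
$\eps\log(1/\eps)<\delta$. By Lemma~\ref{lem:stable} it remains to displace
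$S_1$. This hypersurface lies in $K=K_1\times S^1\times[-1,1]$, which is
admissible with
$$
 F_K(\dot q,\dot z)=|\dot q|+\theta(\dot q)+|\dot z| .
$$
The embedded disk $\{\rho\leq\eps\}\times\{0\}\subset\T^3$, oriented clockwise,
has action $2\pi\big(\eps-\delta/\log(1/\eps)\big)<0$. So $K$ is displaceable by
Proposition~\ref{prop:displace}, applied with $M=\T^3$ and $\sigma=0$.\qed

\begin{thebibliography}{ABM}
\bibitem[AS]{AS} A.~Abbondandolo, M.~Schwarz, {\em Estimates and computations
in Rabinowitz--Floer homology}, J. Topol. Anal. 1 (2009).
\bibitem[AB]{AB} L.~Asselle, G.~Benedetti, {\em The Lusternik--Fet theorem for
autonomous Tonelli Hamiltonian systems on twisted cotangent bundles}, J. Topol.
Anal. 8 (2016).
\bibitem[ABM]{ABM} L.~Asselle, G.~Benedetti, M.~Mazzucchelli, {\em Minimal
boundaries in Tonelli Lagrangian systems}, Int. Math. Res. Not. (2021),
arXiv:1705.02488.
\bibitem[BF]{BF} Y.~Bae, U.~Frauenfelder, {\em Continuation homomorphism in
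Rabinowitz Floer homology for symplectic deformations}, Math. Proc. Cambridge
Philos. Soc. 151 (2011).
\bibitem[BuP]{BuP} K.~Burns, G.P.~Paternain, {\em Anosov magnetic flows,
critical values and topological entropy}, Nonlinearity 15 (2002).
\bibitem[BP]{BP} L.~Butler, G.P.~Paternain, {\em Magnetic flows on
Sol-manifolds: dynamical and symplectic aspects}, Comm. Math. Phys. 284 (2008).
\bibitem[CFP]{CFP} K.~Cieliebak, U.~Frauenfelder, G.P.~Paternain, {\em
Symplectic topology of Ma\~n\'e's critical values}, Geom. Topol. 14 (2010),
1765--1870.
\bibitem[Co]{Co} G.~Contreras, {\em The Palais--Smale condition on contact type
energy levels for convex Lagrangian systems}, Calc. Var. 27 (2006).
\bibitem[CMP]{CMP} G.~Contreras, L.~Macarini, G.P.~Paternain, {\em Periodic
orbits for exact magnetic flows on surfaces}, Int. Math. Res. Not. (2004).
\bibitem[DGI]{DGI} G.~Dimitroglou Rizell, E.~Goodman, A.~Ivrii, {\em Lagrangian
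isotopy of tori in $S^2\times S^2$ and $\mathbb CP^2$}, Geom. Funct. Anal. 26
(2016).
\bibitem[El]{El} Y.~Eliashberg, {\em Unique holomorphically fillable contact
structure on the 3-torus}, Int. Math. Res. Not. (1996).
\bibitem[Ga]{Ga} D.~Gabai, {\em Foliations and the topology of 3-manifolds},
J. Differential Geom. 18 (1983).
\bibitem[GK]{GK} V.~Ginzburg, E.~Kerman, {\em Periodic orbits in magnetic
fields in dimensions greater than two}, Contemp. Math. 246 (1999).
\bibitem[Gr]{Gr} M.~Gromov, {\em Pseudo holomorphic curves in symplectic
manifolds}, Invent. Math. 82 (1985).
\bibitem[Hi]{Hi} M.~Hirsch, {\em Differential Topology}, Springer, 1976.
\bibitem[Ka]{Ka} J.~Kang, {\em Invariance property of Morse homology on
noncompact manifolds}, arXiv:1012.5571.
\bibitem[LS]{LS} F.~Laudenbach, J.-C.~Sikorav, {\em Hamiltonian disjunction and
limits of Lagrangian submanifolds}, Int. Math. Res. Not. (1994).
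\bibitem[MP]{MP} L.~Macarini, G.P.~Paternain, {\em On the stability of Ma\~n\'e
critical hypersurfaces}, Calc. Var. 39 (2010), arXiv:0910.5728.
\bibitem[Ma]{Ma} R.~Ma\~n\'e, {\em Generic properties and problems of
minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).
\bibitem[Me]{Me} W.~Merry, {\em On the Rabinowitz Floer homology of twisted
cotangent bundles}, Calc. Var. 42 (2011), arXiv:1002.0162.
\bibitem[Po]{Po} L.~Polterovich, {\em An obstacle to non-Lagrangian
intersections}, in: The Floer Memorial Volume, Birkh\"auser, 1995.
\bibitem[Su]{Su} D.~Sullivan, {\em Cycles for the dynamical study of foliated
manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem[Th]{Th} W.~Thurston, {\em A norm for the homology of 3-manifolds},
Mem. Amer. Math. Soc. 59 (1986), no.~339.
\bibitem[We]{We} C.~Wendl, {\em Strongly fillable contact manifolds and
$J$-holomorphic foliations}, Duke Math. J. 151 (2010), arXiv:0806.3193.
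\bibitem[Wi]{Wi} F.W.~Wilson, {\em On the minimal sets of non-singular vector
fields}, Ann. of Math. 84 (1966).
\end{thebibliography}
\end{document}
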